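\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\wgt}{\mathrm{Wgt}}
\newcommand{\val}{\mathrm{Val}}

\begin{document}
\title[No exceptional times without integrability]{No exceptional times for bigeodesics in non-integrable Brownian last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Brownian last passage percolation in which the rows have arbitrary
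variances, bounded away from zero and infinity, and evolve by the
Ornstein--Uhlenbeck dynamics. No exact solution is known when the variances
are unequal. We prove that, for every stationary sequence of variances,
almost surely there is no time at which a non-trivial bigeodesic exists.
The main estimate holds for every deterministic sequence: during the
critical time $n^{-1/3}$, the geodesics between two KPZ-scale windows at
distance $n$ visit $O(n)$ cells in the bulk, with bounds on all moments.
The proof uses no integrable input. The KPZ scales come from an integration
by parts identity whose only surviving term sits at the point where two
geodesics separate. The control of nearly optimal paths comes from
log-concavity.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In last passage percolation (LPP), a geodesic is a directed path of largest
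weight between its endpoints in a random environment. A bigeodesic is a
doubly infinite path all of whose finite pieces are geodesics. Apart from
lines parallel to the axes, planar models are expected to have none. If the
environment evolves in a stationary way, bigeodesics could still appear at
a null set of random times. This is what happens to infinite clusters in
critical planar percolation \cite{SS10,GPS10}. Bhatia \cite{Bha25a} asked
whether it happens to bigeodesics, and posed the question first of all for
models that are not exactly solvable.

The problem is exactly critical. A given cell should lie on some geodesic
of length $n$ with probability of order $n^{-1/3}$, and such geodesics
should be renewed about $n^{1/3}$ times in a unit of time. To rule out
exceptional times along these lines, one needs the Kardar--Parisi--Zhang
(KPZ) scales with no logarithmic loss, and a dynamical estimate of the same
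precision. We obtain both for a family of models with no known exact
solution, and conclude that there are no exceptional times.

\subsection{Previous work}

Static bigeodesics were ruled out in exponential LPP in \cite{BHS22,BBS20},
and recently in planar first passage percolation with general continuous
weights, under a moment condition, in \cite{OAI26}. Other recent results
beyond integrability include differentiability of the LPP limit shape
\cite{JRS26} and fluctuation bounds for rotationally invariant models
\cite{BSS26,ABR26}. These works concern a single environment.

The results on exceptional times for bigeodesics have been for integrable
models. In exponential LPP, \cite{Bha25a} shows that the origin lies on a
geodesic of length $n$ at some time in $[0,1]$ with probability at least
$c/\log n$. In Brownian LPP (BLPP) with block resampling, the exceptional
times have dimension at most $1/2$ by \cite{Bha25b}, and dimension zero by
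\cite{Bha26a}. The latter paper is our starting point. It bounds the
expected number of cells visited during the critical time by
$n\exp\{C(\log\log n)^2\}$. Its last section asks whether the true order is
$n$, and explains why this, together with reversibility, should exclude
exceptional times. For the Ornstein--Uhlenbeck (OU) dynamics on BLPP, the
critical time $n^{-1/3}$ was identified in \cite{GH24} and sharpened in
\cite{Bha26b}. These BLPP papers rely on the Brownian Gibbs property, which
is not available for the models considered here.

\subsection{Dynamical BLPP with general variances}

Fix $\Lambda\ge1$ and a sequence $v=(v_j)_{j\in\ZZ}$ in $[1,\Lambda]$. Row
$j$ carries a two-sided Brownian motion $W_j^t$ of variance $v_j$, which
evolves in the dynamical time $t\in\RR$ by the OU dynamics. That is, $W$ is
the continuous centered Gaussian field with
\[
 \EE\,W_j^s(x)W_k^t(y)=\mathbf 1_{j=k}\,v_j\,e^{-|t-s|}\,
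 \frac{|x|+|y|-|x-y|}2 .
\]

We think of \emph{level} $j$ as lying between rows $j$ and $j+1$. The
\emph{slab} $(i,k]$ consists of rows $i+1,\dots,k$ and has height $k-i$. A
\emph{staircase} across it from $x$ to $y$ is a sequence
$x=\gamma(i)\le\dots\le\gamma(k)=y$. It occupies the segment
$[\gamma(j-1),\gamma(j)]$ of row $j$, and consecutive segments are joined by
vertical steps. Put
\[
 \wgt^t(\gamma)=\sum_{j=i+1}^k\bigl(W^t_j(\gamma(j))-W^t_j(\gamma(j-1))\bigr),
 \qquad T^t_{i,k}(x,y)=\max_\gamma\wgt^t(\gamma).
\]
Every maximiser is a geodesic. A bigeodesic is \emph{non-trivial} if it is
neither a horizontal nor a vertical line. A \emph{cell} is a segment
$[z,z+1]\times\{j\}$ with $z,j\in\ZZ$.

Constant $v$ gives the usual BLPP. In general, $T$ describes Brownian queues
in tandem with different service variances. Already for $v_j$ alternating
between two values, the criterion of Harrison and Williams \cite{HW87} for a
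product form equilibrium fails, and no formula for the law of $T$ is known.

\subsection{Main results}

\begin{theorem}[No exceptional times]\label{thm:main}
Let $v$ be a stationary random sequence in $[1,\Lambda]$, and given $v$ let
$W$ be as above. Almost surely, there is no $t\in\RR$ for which $W^t$ has a
non-trivial bigeodesic.
\end{theorem}

This covers i.i.d.\ variances and, after a uniform shift, all periodic ones,
including the constant sequence. All directions are treated at once, and
geodesics are not assumed to be unique.

The theorem rests on a finite estimate that needs no stationarity. For
intervals $I,J$, let $X_n(I,J)$ be the number of cells in rows
$n/4<j\le3n/4$ that are visited, at some time $t\in[0,n^{-1/3}]$, by some
geodesic across $(0,n]$ from $I$ to $J$. In the language of
\cite{Bha25b,Bha26a}, this is the size of a hitset.

\begin{theorem}[Linear hitsets]\label{thm:hit}
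For $L,q\ge1$ there is $C=C(\Lambda,L,q)$ with the following property. Let
$v$ be any deterministic sequence in $[1,\Lambda]$ and let $n$ be a power of
two. Let $I,J$ be compact intervals of length at most $n^{2/3}$ with
$y-x\in[n/L,Ln]$ for all $x\in I$, $y\in J$. Then
\[
 \EE\,X_n(I,J)^q\le Cn^q .
\]
\end{theorem}

The order is sharp, since one geodesic visits at least $n/2$ of these cells.
This is the linear bound asked for in \cite[Section 9]{Bha26a}, here for OU
dynamics and horizontal windows. We do not treat block resampling, and our
tail bound is superpolynomial rather than stretched exponential.

\subsection{Diffusive bounds for passage times}

The next statement replaces exact formulas. Write $\bar T=T-\EE T$.

\begin{theorem}[Diffusive increments and the mean]\label{thm:diff}
Let $v$ be any deterministic sequence in $[1,\Lambda]$. For all $i<k$,
$x\le y$, $x'\le y'$ and $q\ge1$,
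\begin{equation}\label{eq:inc}
 \|\bar T^t_{i,k}(x,y)-\bar T^{t'}_{i,k}(x',y')\|_q
 \le C_q\bigl(|x-x'|+|y-y'|+(y-x)|t-t'|\bigr)^{1/2}.
\end{equation}
Moreover, there is a sequence $(a_j)_{j\in\ZZ}$ with $a_0=0$ and
$a_{j+1}-a_j\asymp1$ such that $S_{i,k}(x,y):=2\sqrt{(a_k-a_i)(y-x)}$
satisfies
\begin{equation}\label{eq:mean}
 S_{i,k}(x,y)-\EE T_{i,k}(x,y)\asymp(k-i)^{-1/6}\sqrt{y-x}.
\end{equation}
The constants depend only on $\Lambda$ and, where indicated, on $q$.
\end{theorem}

\noindent\textbf{Outline of the paper.}
Sections \ref{sec:prelim} and \ref{sec:outline} contain conventions and a
sketch of the argument. Theorem \ref{thm:diff} is proved in Section
\ref{sec:ibp} and turned into geometric estimates in Section \ref{sec:reg}.
Section \ref{sec:avoid} studies paths that avoid a geodesic. Theorems
\ref{thm:hit} and \ref{thm:main} are proved in Sections \ref{sec:multi} and
\ref{sec:exc}.

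\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Until Section \ref{sec:completion}, $v$ is deterministic. Constants depend
only on $\Lambda$, on $L$ where it appears, and on their subscripts. We
write $X=O_*(b)$ if $\|X\|_q\le C_qb$ for every $q$. A bound containing $C_q$
is asserted for every $q$. Put
\[
 w_m=m^{2/3},\qquad \sigma_m=m^{1/3}.
\]
An omitted dynamical time is zero. We also write $T^t(u,u')$ for the passage
time between points $u,u'\in\RR\times\ZZ$, and $\gamma[u,u']$ for the piece
of $\gamma$ between two of its points. In this notation, a position at level
$l$ is placed on row $l$ when it ends a piece and on row $l+1$ when it starts
one.

The law of the dynamical environment is invariant under horizontal
translation and Brownian scaling. Rotation by $180^\circ$ gives the same
model with $v$ reversed.

\subsection{Geodesics}
Two staircases \emph{meet} in a row if their segments in that row intersect.
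They \emph{avoid} each other in a slab if they meet in none of its rows, and
then one lies strictly to the left of the other throughout the slab. If two
geodesics meet twice, exchanging the pieces between the meeting points gives
geodesics again.

A continuous Gaussian process on a $\sigma$-compact metric space, whose
increments between distinct points have positive variance, almost surely has
at most one maximiser \cite[Lemma 2.6]{KP90}. In particular, time-zero
geodesics between points of $\QQ\times\ZZ$ are almost surely unique.

\begin{lemma}\label{lem:noskip}
For fixed $x<y$, the geodesic across $(i,k]$ from $x$ to $y$ almost surely
has positive length in every row.
\end{lemma}

\begin{proof}
Assume $k-i\ge2$ and fix a row $j$. Let $\gamma$ be the best staircase with
zero length in row $j$, and put $z=\gamma(j)$. Both are independent of $W_j$.
Suppose $\gamma$ has positive length in a later row, and let $b$ be the first
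such row. By Davis \cite{Dav83}, a standard Brownian motion $B$ satisfies
$\sup_z\liminf_{u\downarrow0}(B(z+u)-B(z))/\sqrt u=1$ almost surely. So there
are $u_r\downarrow0$, independent of $W_j$, with
$W_b(z+u_r)-W_b(z)\le2\sqrt{\Lambda u_r}$. By Blumenthal's zero-one law,
$W_j(z+u_r)-W_j(z)$ exceeds this bound for infinitely many $r$. Moving
$[z,z+u_r]$ from row $b$ to row $j$ then improves $\gamma$. If there is no
such $b$, use an earlier row and argue to the left of $z$.
\end{proof}

\subsection{Gaussian inequalities}
We use three classical facts about jointly Gaussian variables.
\begin{itemize}
\item[(G1)] If two countable families have nonnegative cross-covariances,
then the events that each family lies below prescribed thresholds are
positively correlated. This is Slepian's inequality \cite{Sle62}.
\item[(G2)] For countable families, the function
$s\mapsto\PP(Z_\alpha\le b_\alpha\ \forall\alpha,\ Z'_\beta\le b'_\beta-s\
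\forall\beta)$ is log-concave. This follows from Pr\'ekopa's theorem
\cite{Pre73}.
\item[(G3)] If $F$ is $\ell$-Lipschitz in the Cameron--Martin norm, then
$\|F(W^t)-F(W^{t'})\|_q\le C_q\ell|t-t'|^{1/2}$ and
$\|F-\EE F\|_q\le C_q\ell$. This is the rotation argument of \cite{Pis86};
see \cite[Theorem 5]{Bha26a} for its use in BLPP.
\end{itemize}
For $T_{i,k}(x,y)$ we may take $\ell^2=\Lambda(y-x)$.

\section{Outline of the proof}\label{sec:outline}

\noindent\textbf{The KPZ scales.}
Moving the endpoint of a geodesic is equivalent to applying a symmetry to the
white noise. The generator $A$ of this symmetry is antisymmetric. Gaussian
integration by parts then expresses the growth of an increment of $T$ through
a pairing $\langle f_\gamma,Af_{\gamma'}\rangle$ of two geodesics in the
\emph{same} environment. The pairing vanishes where they coincide and where
they are disjoint. What remains is essentially half the variance of the row
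in which they separate. We know little about that row, but its variance lies
in $[1,\Lambda]$. So increments are diffusive, and this forces the exponents
$1/3$ and $2/3$. The closest earlier argument we know is that of Gu and
Quastel \cite{GQ24}, who use Stein's method and integration by parts to
reprove that Brownian motion is invariant for the KPZ equation.

\smallskip\noindent\textbf{Nearly optimal paths meet the geodesic.}
Condition on a geodesic and on the noise along it. The probability that it
beats all paths avoiding it, at all nearby times, by a margin $s$ is
log-concave in $s$. For slightly negative $s$ this probability is close to
one, by stability. For $s$ on the fluctuation scale it is not too small, by a
barrier construction. Hence it is also close to one for slightly positive
$s$. Conditioning on a geodesic and then using positive correlation goes back
to \cite{BSS14}, and was used dynamically in \cite{GH24}.

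\smallskip\noindent\textbf{Few geodesics.}
To apply this to all endpoints at once, we show that a bounded number of
points pierce all geodesics across a box. The geometric ingredients, thin
corridors and chains of disjoint geodesics, follow \cite{BHS22}.

\smallskip\noindent\textbf{Counting with no loss.}
As in \cite{Bha26a,Bha26b}, the time $n^{-1/3}$ is more and more subcritical
at smaller scales. Thus the places at scale $m$ where a nearly optimal path
can avoid a geodesic have density at most a small power of $m/n$. We charge
each visited cell to the \emph{smallest} scale at which it lies in such a
place. Below that scale, the moving geodesic follows one of a few time-zero
geodesics. The charges are summable over scales.

\section{Diffusive bounds from integration by parts}\label{sec:ibp}

\subsection{The identity}
Let $\xi$ be an isonormal Gaussian process on a Hilbert space, with Malliavin
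derivative $D$ and Sobolev space $\mathbb D^{1,2}$; see \cite{Nua06}. Let
$U_s=e^{sA}$ be a strongly continuous orthogonal group. For a functional $G$,
let $G_s$ be obtained by replacing each $\xi(f)$ with $\xi(U_sf)$. The next
lemma is a standard fact about second quantisation.

\begin{lemma}\label{lem:ibp}
Let $F,G\in\mathbb D^{1,2}$. Suppose that $G_s$ has an $L^2$ derivative
$\dot G$ at $s=0$, and that $DG$ lies in the domain of $A$ with
$\EE\|A\,DG\|^2<\infty$. Then $\EE[F\dot G]=\EE\langle DF,A\,DG\rangle$.
\end{lemma}

\begin{proof}
By density, let $F$ be a polynomial in $\xi(f_1),\dots,\xi(f_r)$ with each
$f_i$ in the domain of $A$. Then $\dot F=\sum_i\partial_iF\,\xi(Af_i)$, and
integration by parts gives
\[
 \EE[G\dot F]=\EE\langle DG,A\,DF\rangle
 +\EE\Bigl[G\sum_{i,j}\partial_i\partial_jF\,\langle f_j,Af_i\rangle\Bigr].
\]
The last sum vanishes because $A$ is antisymmetric. As $\EE[F_sG_s]$ is
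constant, $\EE[F\dot G]=-\EE[G\dot F]=\EE\langle DF,A\,DG\rangle$.
\end{proof}

We apply this to two profiles. For a slab $(i,k]$, and for a base row
$i_0<k$, let
\[
 R(u)=e^{-u/2}T_{i,k}(0,e^u),\qquad
 h_k(y)=\sup_{x\le y}\bigl\{W_{i_0}(x)+x+T_{i_0,k}(x,y)\bigr\}.
\]
Also put $h_{i_0}(y)=W_{i_0}(y)+y$. The process $R$ is stationary, and
$h_k(y)-y$ has stationary centered increments.

\begin{proposition}\label{prop:stein}
For $u<u'$ we have $R(u')-R(u)=O_*(\sqrt{u'-u})$. For $x<y$, the variable
$\Delta=h_k(y)-h_k(x)-(y-x)$ is $O_*(\sqrt{y-x})$ and satisfies
$\EE\Delta^2\ge y-x$. The constants do not depend on the number of rows.
\end{proposition}

\begin{proof}
Let $\xi$ be the white noise on the finitely many rows involved. Then
$\wgt(\gamma)=\xi(f_\gamma)$, where $f_\gamma$ equals $\sqrt{v_j}$ on the
segment of $\gamma$ in row $j$ and vanishes elsewhere.

\smallskip\noindent\textbf{Step 1. Smoothing.}
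For $R$ we use the dilations $U_sf(x)=e^{-s/2}f(e^{-s}x)$ in every row. Let
$\psi_\varepsilon$ be a smooth even probability density on
$[-\varepsilon,\varepsilon]$ and put $\Pi=\int\psi_\varepsilon(s)U_s\,ds$.
Define $R^\varepsilon$ using the weights $\xi(\Pi f_\gamma)$. This is LPP in
smoothed rows, which converge locally uniformly to the $W_j$. We have
\[
 R^\varepsilon(u)=\max_{\gamma:0\to1}\xi(U_u\Pi f_\gamma).
\]
So $R^\varepsilon$ is stationary and locally Lipschitz, with Lipschitz
constants that have all moments, and $G=R^\varepsilon(u')$ satisfies
$G_s=R^\varepsilon(u'+s)$. Since $G$ is a convex Lipschitz function of the
noise, almost surely $DG=e^{-u'/2}\Pi f_{\gamma'}$ for every smoothed
geodesic $\gamma'$ to $e^{u'}$. Let $\gamma$ be a smoothed geodesic to $e^u$
and put $\Delta^\varepsilon=R^\varepsilon(u')-R^\varepsilon(u)$. For a
polynomial $\Phi$, Lemma \ref{lem:ibp} with $F=\Phi'(\Delta^\varepsilon)$ gives
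\begin{equation}\label{eq:heat}
 \frac{d}{du'}\EE\Phi(\Delta^\varepsilon)
 =\EE\bigl[\Phi''(\Delta^\varepsilon)\,\kappa_\varepsilon\bigr],
 \qquad \kappa_\varepsilon=\langle D\Delta^\varepsilon,A\,DG\rangle .
\end{equation}
By antisymmetry,
$\kappa_\varepsilon=-e^{-(u+u')/2}\langle\Pi f_\gamma,A\Pi f_{\gamma'}\rangle$.
Also
\begin{equation}\label{eq:pair}
 \langle\Pi f,A\Pi g\rangle
 =\int(\psi_\varepsilon*\psi_\varepsilon)(s)\,
 \frac{d}{ds}\langle f,U_sg\rangle\,ds .
\end{equation}
Thus $\kappa_\varepsilon$ is bounded uniformly in $\varepsilon$, by a constant
that may depend on the number of rows.

\smallskip\noindent\textbf{Step 2. The limit of the pairing.}
Consider the unsmoothed geodesics to $e^u$ and $e^{u'}$, and let $j_*$ be the
last row in which they meet. By uniqueness they agree before this row. They
occupy segments $[b_0,b]$ and $[b_0,b']$ in it, with $b<b'$, and they avoid
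each other afterwards. Lemma \ref{lem:noskip} gives $b_0<b$.

The smoothed geodesics converge to these two. For small $\varepsilon$ they
therefore meet in row $j_*$, and we may choose them to agree before it. The
rows before $j_*$ contribute nothing to the pairing, by antisymmetry. The rows
after $j_*$ contribute nothing by \eqref{eq:pair}. The contribution of row
$j_*$ converges to $v_{j_*}$ times the mean of the two one-sided derivatives
at zero of
\[
 s\mapsto e^{-s/2}\,\bigl|[b_0,b]\cap[e^sb_0,e^sb']\bigr| .
\]
This mean is $-(b-b_0)/2-b_0/2=-b/2$. Since $b\le e^u$, almost surely
\[
 \kappa_\varepsilon\longrightarrow\tfrac12v_{j_*}b\,e^{-(u+u')/2}
 \in[0,\Lambda/2].
\]
Integrate \eqref{eq:heat} in $u'$ and let $\varepsilon\to0$. With
$\Phi(x)=x^{2p}$, induction on $p$ shows that the even moments of
$R(u')-R(u)$ are at most those of a centered Gaussian of variance
$\Lambda(u'-u)$.

\smallskip\noindent\textbf{Step 3. The profile $h_k$.}
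Now use the translations $U_sf(x)=f(x-s)$, smooth in the same way, and take
\[
 G=h^\varepsilon_k(y)-y-W^\varepsilon_{i_0}(y+1).
\]
This is a function of the increments of the rows, and $G_s$ is the same
expression at $y+s$. Because of the drift, the exit point from row $i_0$ has
all moments, uniformly in $\varepsilon$, so Lemma \ref{lem:ibp} applies. The
smoothed increment $\Delta^\varepsilon$ depends only on the noise to the left
of $y+\varepsilon$. It is therefore independent of the derivative of
$W_{i_0}^\varepsilon$ at $y+1$, and \eqref{eq:heat} holds with $d/dy$ in place
of $d/du'$.

Regard the geodesics to $x$ and $y$ as entering row $i_0$ from $-\infty$. The
proof of Lemma \ref{lem:noskip} applies to them, and again only the last
common row $j_*\ge i_0$ contributes. In this row $D\Delta^\varepsilon$ is the
smoothing of $\sqrt{v_{j_*}}\,\mathbf 1_{[b,b']}$. Likewise $DG$ is the
smoothing of $\sqrt{v_{j_*}}\,\mathbf 1_{[b_0,b']}$ if $j_*>i_0$, and of
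$-\sqrt{v_{j_*}}\,\mathbf 1_{[b',y+1]}$ if $j_*=i_0$. In both cases
\eqref{eq:pair} gives
\[
 \kappa_\varepsilon\longrightarrow v_{j_*}/2\in[1/2,\Lambda/2].
\]
The upper bounds follow as before, and $\Phi(x)=x^2$ gives the lower bound.
\end{proof}

\subsection{Increments and the mean}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
Let $\bar R=R-\EE R$, which is $O_*(1)$ by (G3). For $0<y<y'$,
\[
 |\bar T(0,y')-\bar T(0,y)|\le\sqrt y\,|\bar R(\log y')-\bar R(\log y)|
 +(\sqrt{y'}-\sqrt y)\,|\bar R(\log y')|=O_*(\sqrt{y'-y}).
\]
Rotation gives the same bound in the first variable, and (G3) gives the bound
in $t$. This proves \eqref{eq:inc}.

Fix $i_0$ and set $a_k=\EE h_k(0)$. Let $i_0\le i<k$. By scaling,
$\EE T_{i,k}(x,y)=2\sqrt{\mu(y-x)}$ for some $\mu=\mu_{i,k}\ge0$. Decomposing
$h_k(0)$ at level $i$ gives
\[
 a_k-a_i-\mu=\EE\sup_{x\ge0}\bigl\{V(x)-(\sqrt x-\sqrt\mu)^2\bigr\},
 \qquad V(x)=h_i(-x)-h_i(0)+x+\bar T_{i,k}(-x,0).
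\]
We claim that the right side is of order $(1+\mu)^{1/3}$. As $V$ is centered,
we may replace it by $V-V(\mu)$.

By the increment bounds and Kolmogorov's criterion, the supremum of
$|V(x)-V(\mu)|$ over $|x-\mu|\le d$ is $O_*(\sqrt d)$. The penalty at distance
$d$ from $\mu$ is of order $\min(d,d^2/\mu)$. Summing over dyadic
$d\ge(1+\mu)^{2/3}$ gives the upper bound.

For the lower bound, keep only $x=\mu$ and $x=\mu+d$. The second and fourth
moment bounds of Proposition \ref{prop:stein} show that the positive part of a
centered increment of $h_i$ over a distance $d$ has mean at least $c\sqrt d$.
Since $\bar T_{i,k}$ is centered and independent of $h_i$, Jensen's inequality
gives $\EE(V(\mu+d)-V(\mu))_+\ge c\sqrt d$. If $d$ is a small constant times
$(1+\mu)^{2/3}$, the penalty is at most half of this. The claim follows.

For $k=i+1$ we have $\mu=0$, so $a_{i+1}-a_i\asymp1$. Consequently
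$1+\mu_{i,k}\asymp k-i$ and
\begin{equation}\label{eq:mu}
 a_k-a_i-\mu_{i,k}\asymp(k-i)^{1/3}.
\end{equation}
Take a subsequential limit of $(a_k-a_0)_k$ as $i_0\to-\infty$. It satisfies
\eqref{eq:mu} for all $i<k$, and this is equivalent to \eqref{eq:mean}.
\end{proof}

\section{Geometric regularity on the KPZ scale}\label{sec:reg}

We measure heights with the sequence $(a_j)$. The \emph{slope} of endpoints
$x,y$ across $(i,k]$ is $\rho=(y-x)/(a_k-a_i)$, and their \emph{chord} is
$j\mapsto x+\rho(a_j-a_i)$. A \emph{box} of height $m$ is a slab of that
height with two compact intervals $I,J$ of length at most $w_m$, such that all
slopes from $I$ to $J$ lie in $[1/4,4]$. By the Cauchy--Schwarz inequality,
$S$ is superadditive under concatenation.

\begin{proposition}\label{prop:reg}
Consider a box of height $m$ and let $0<\varepsilon\le1$. Let all suprema run
over $x\in I$, $y\in J$ and $0\le t\le\varepsilon m^{-1/3}$.
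\begin{itemize}
\item[(a)] The supremum of the horizontal distance, over all levels, between
any geodesic and its chord is $O_*(w_m)$.
\item[(b)] $\sup|T^t-S|=O_*(\sigma_m)$.
\item[(c)] $\sup|T^t-T^0|=O_*(\varepsilon^{1/4}\sigma_m)$.
\item[(d)] There are $c_0,c_1>0$ such that $\EE\sup(T^t-S)\le-c_1\sigma_m$
whenever $|I|,|J|\le c_0w_m$ and $\varepsilon\le c_0$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{eq:inc} and Kolmogorov's criterion, $\bar T^t(x,y)/\sigma_m$ has
$1/4$-H\"older seminorm $O_*(1)$ as a function of $(x/w_m,y/w_m,tm^{1/3})$.
This gives (c). Together with \eqref{eq:mean} it gives (d).

For (a) we may assume that $m$ is large. Let $l$ be a middle level of the slab
$(i,k]$. The position of a geodesic at level $l$ maximises
$z\mapsto T^t_{i,l}(x,z)+T^t_{l,k}(z,y)$. The mean of this function is
$2\sqrt{\mu_{i,l}(z-x)}+2\sqrt{\mu_{l,k}(y-z)}$. It has second derivative at
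most $-c/m$, and by \eqref{eq:mu} its maximiser is within $O(m^{1/3})$ of the
chord. Within distance $d\ge w_m$ of the chord, the centered function
oscillates by $O_*(\sqrt d)$, jointly in $x,y,z,t$. A union bound over dyadic
$d$ shows that the largest deviation at level $l$ is $O_*(w_m)$. The same
holds for slopes in $[1/8,8]$.

Now let $2\le K\le m^{1/10}$, and bisect the slab repeatedly until the heights
are of order $w_m$. In generation $r$, allow a deviation
$K2^{r/6}w_{m2^{-r}}$ at the middle level of every sub-slab, for all endpoints
within $CKw_m$ of the original chords with slope in $[1/8,8]$. This involves
$O(K^22^{7r/3})$ boxes, so the total failure probability is at most
$C_qK^{-q}$. The allowed deviations add up to $O(Kw_m)$. They change slopes by
$O(Km^{-1/6})$ in total, so the slopes stay in range. Between the final
levels, monotonicity of staircases costs another $O(w_m)$. This proves the
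tail bound for $K\le m^{1/10}$. That suffices, because the deviation is always
$O(m)$.

For (b), fix $x,y$ and a large $K$, and let $T'$ be the passage time between
the endpoints translated by $3Kw_m$. By \eqref{eq:inc},
$T-T'=O_*(\sqrt K\sigma_m)$. By (a), except with probability $C_qK^{-q}$, both
equal the maxima over staircases within $Kw_m$ of the respective chords. These
restricted maxima are independent. So an independent copy $T''$ of $T$
satisfies $\PP(|T-T''|>K\sigma_m)\le C_qK^{-q}$, and $\bar T=O_*(\sigma_m)$.
Now use \eqref{eq:mean} and the H\"older bound.
\end{proof}

\section{Paths that avoid a geodesic}\label{sec:avoid}

\subsection{Conditioning on the geodesic}\label{sec:setting}
Fix a slab $(i,k]$ of height $m$, a number $z$, and $K$ with
$K_0\le K\le m^{1/10}$, where $K_0$ is a large constant. The \emph{tube} $\cU$
with \emph{allowance} $K$ is the set of staircases with
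$|\pi(j)-a_j-z|\le Kw_m$ at every level. Let $I,J$ be its cross-sections at
levels $i$ and $k$. Given deterministic continuous functions $X$ on $I$ and
$Y$ on $J$, set
\[
 \val^t(\pi)=X(\pi(i))+\wgt^t(\pi)+Y(\pi(k)).
\]
Let $\Gamma$ be the almost surely unique maximiser of $\val^0$ among all
staircases from $I$ to $J$, and let $M=\val^0(\Gamma)$. The estimates below
are uniform in $X$ and $Y$.

Put $g=m/K^2$ and $r=c_0w_g/4$. Choose \emph{grid levels} that divide the slab
into sub-slabs with heights in $[g/2,2g]$. Two intervals of length $2r$ that
meet the tube at consecutive grid levels form a box $B$, since $K^3m^{-1/3}$
is small. Let $Z_B$ be the supremum of $T^t-S$ over its endpoints and over
$0\le t\le m^{-1/3}$. By Proposition \ref{prop:reg},
\begin{equation}\label{eq:ZB}
 \EE Z_B\le-c\,\sigma_g,\qquad Z_B=O_*(\sigma_g),\qquad
 K^2\sigma_g=K^{4/3}\sigma_m .
\end{equation}
Write $S(\pi)=S_{i,k}(\pi(i),\pi(k))$. If $\pi$ passes through the boxes
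$B_1,B_2,\dots$, superadditivity gives
\begin{equation}\label{eq:sumZ}
 \wgt^t(\pi)-S(\pi)\le\textstyle\sum_lZ_{B_l}\qquad(0\le t\le m^{-1/3}).
\end{equation}

To condition on the geodesic, we discretise. Let $\cA$ increase through finite
sets of staircases from $I$ to $J$ with dense union. The maximiser
$\Gamma_\cA$ of $\val^0$ over $\cA$ converges to $\Gamma$, and its value
$M_\cA$ increases to $M$. A staircase that avoids $\Gamma$ also avoids
$\Gamma_\cA$ eventually.

For $\gamma\in\cA$, let $\cG_\gamma$ be generated by the time-zero white noise
on the segments of $\gamma$. Given $\cG_\gamma$, the event
$\{\Gamma_\cA=\gamma\}$ puts upper bounds on the weights that the other members
of $\cA$ collect off $\gamma$. The variables $\wgt^t(\pi)$, with $\pi$ avoiding
$\gamma$, are independent of $\cG_\gamma$. They have nonnegative covariances
with those weights. So (G1) and (G2) apply to these two families,
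conditionally on $\cG_\gamma$. By continuity, countably many pairs $(t,\pi)$
suffice.

\begin{lemma}[No close companion]\label{lem:close}
Except with probability $C_qK^{-q}$, there is no $\pi\in\cU$ that avoids
$\Gamma$, is at distance less than $r$ from it at every grid level, and has
$\wgt^0(\pi)\ge S(\pi)-K\sigma_m$.
\end{lemma}

\begin{proof}
By Fatou's lemma it suffices to prove this for $\Gamma_\cA$. By (G1), the
probability of such a $\pi$ given $\Gamma_\cA=\gamma$ is at most its
unconditional probability for the fixed staircase $\gamma$. In that case the
boxes in \eqref{eq:sumZ} can be chosen deterministically, centered on
$\gamma$. They lie in disjoint slabs, so the $Z_{B_l}$ are independent. By
\eqref{eq:ZB}, their sum has mean at most $-cK^{4/3}\sigma_m$ and fluctuations
$O_*(K^{1/3}\sigma_m)$.
\end{proof}

\begin{lemma}[Nearly optimal paths meet the geodesic]\label{lem:meet}
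Let $0<\eta\le1$. Except with probability $CK^7\eta+C_qK^{-q}$, every
$\pi\in\cU$ that satisfies $\val^t(\pi)>M-\eta\sigma_m$ for some
$0\le t\le\eta^8m^{-1/3}$ meets $\Gamma$.
\end{lemma}

\begin{proof}
Cover the cross-sections of the tube at the grid levels by intervals of length
$2r$. This gives $O(K^{20/3})$ boxes. By \eqref{eq:ZB}, each has
$Z_B\le-c\sigma_g/2$ with probability bounded below. Hence (G1) and
\eqref{eq:sumZ} give the barrier estimate
\begin{equation}\label{eq:barrier}
 \PP\bigl(\wgt^t(\pi)\le S(\pi)-2K\sigma_m\text{ for all }\pi\in\cU,\
 0\le t\le m^{-1/3}\bigr)\ge e^{-K^7}.
\end{equation}

Let $V_\gamma$ be the supremum of $\val^t(\pi)$ over
$0\le t\le\eta^8m^{-1/3}$ and $\pi\in\cU$ avoiding $\gamma$. By (G2), the
function
\[
 \varphi_\gamma(s)=
 \frac{\PP(\Gamma_\cA=\gamma,\ V_\gamma\le\val^0(\gamma)-s\mid\cG_\gamma)}
      {\PP(\Gamma_\cA=\gamma\mid\cG_\gamma)}
\]
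is log-concave whenever the denominator is positive. Let
$M_*=\max_{I\times J}(X+S+Y)$. On the $\cG_\gamma$-measurable event
$\{\val^0(\gamma)\ge M_*-K\sigma_m\}$, (G1) and \eqref{eq:barrier} give
\[
 \varphi_\gamma(K\sigma_m)\ge\PP(V_\gamma\le M_*-2K\sigma_m)\ge e^{-K^7}.
\]
Put $s=\eta\sigma_m$. Then $s=(1-\alpha)(-s)+\alpha K\sigma_m$ with
$\alpha\le\eta$. On the same event, therefore,
\[
 \varphi_\gamma(s)\ge\varphi_\gamma(-s)^{1-\alpha}e^{-\alpha K^7}
 \ge\varphi_\gamma(-s)-K^7\eta .
\]
Averaging over $\cG_\gamma$ and summing over $\gamma$, we obtain
\[
 \PP(V_{\Gamma_\cA}>M_\cA-s)\le\PP(V_{\Gamma_\cA}>M_\cA+s)+K^7\eta
 +\PP(M_\cA<M_*-K\sigma_m).
\]
Now $V_{\Gamma_\cA}\le M+\sup|T^t-T^0|$ and $M\ge M_*-\sup|T^0-S|$, where the
suprema run over $I\times J$, a union of $O(K^2)$ boxes. By Proposition
\ref{prop:reg}(c) with $\varepsilon=\eta^8$, the first term on the right has
limit superior at most $CK^2\eta$. By part (b), the last has limit superior at
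most $C_qK^{-q}$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{Piercing all geodesics of a box}
The \emph{piercing number} of a box is the least size of a subset of
$\QQ\times\ZZ$ that contains a point of every time-zero geodesic from $I$ to
$J$. We fix a minimal such set by taking the first in some enumeration. It
depends only on the rows of the slab.

\begin{proposition}\label{prop:pierce}
The piercing number of a box whose height is a power of two is $O_*(1)$.
\end{proposition}

\begin{proof}
By splitting $I$ and $J$ into four parts and rescaling, it suffices to treat
boxes whose left endpoints have slope one. Let $p_m(Q)$ be the supremum, over
such boxes of height $m$, of the probability that the piercing number exceeds
$Q$. A vertical line between $I$ and $J$ shows that $p_m(Q)=0$ for $Q\ge m$.
We claim that, for $Q$ above some constant,
\begin{equation}\label{eq:rec}
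 p_m(Q)\le C_qQ^{-q}+Q\,p_{m/8}(Q^2).
\end{equation}
For $q\ge2$, iteration then gives
$p_m(Q)\le C_q\sum_{l\ge0}Q^{2^l-1-q2^l}\le C'_qQ^{-q}$, as required.

Let $Q<m$ and $K=Q^{1/11}$. Divide the slab into eight equal parts, and give
each the tube with allowance $K$ around the chord of the left endpoints. By
Proposition \ref{prop:reg}, except with probability $C_qQ^{-q}$, every
geodesic of the box lies in these tubes, and its piece $\pi$ in each part has
weight at least $S(\pi)-K\sigma_{m/8}$.

Cover the endpoint pairs of the first and eighth tubes by $O(K^2)$ rescaled
boxes of slope one. Except with probability $Qp_{m/8}(Q^2)$, their piercing
sets combine into sets $P^-$ and $P^+$ of size at most $Q^3$. Every geodesic
of the original box passes through some $p\in P^-$ and some $p'\in P^+$. Its
piece in the third part is then the maximiser $\Gamma$ of Section
\ref{sec:setting} for $X=T(p,\cdot)$ and $Y=T(\cdot,p')$. These functions and
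the sets $P^\pm$ are independent of the rows of the third part. So we may
apply Lemma \ref{lem:close} conditionally to each of the at most $Q^6$ pairs,
and likewise in the sixth part. The total failure probability is at most
$C_qQ^{-q}$.

Suppose that none of these failures occurs. Say that one geodesic precedes
another if it avoids it, and lies to its left, in the third part. This is a
partial order. Along a chain, the sum of the positions at the grid levels
grows by at least $r$ at each step. So chains have length
$O(K^3w_m/r)\le K^5$, and the geodesics split into at most $K^5$ antichains.
Do the same in the sixth part. We get at most $K^{10}$ classes, such that any
two geodesics in a class meet in both parts. The geodesic from $p$ to $p'$ is
unique, so all members of a class coincide in the fourth part. One point of
$\QQ\times\ZZ$ therefore pierces the whole class. Since $K^{10}\le Q$, this
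proves \eqref{eq:rec}.
\end{proof}

\section{The multiscale hitset estimate}\label{sec:multi}

We now prove Theorem \ref{thm:hit}, and may assume that $n$ is large. After a
translation and a bounded rescaling, the left endpoints of $I$ and $J$ are $0$
and $a_n$, and their lengths are $O(w_n)$. This changes cell counts by a
bounded factor. The \emph{transversal coordinate} of position $x$ at level or
row $j$ is $x-a_j$. Put $\tau=n^{-1/3}$. A \emph{dynamical geodesic} is a
geodesic from $I$ to $J$ at some time $t\in[0,\tau]$.

\subsection{Scales and frames}
Let $m_*$ be the power of two in $[n^{1/1000},2n^{1/1000})$, and put
$N_*=n/m_*$. For each power of two $N\le N_*$ above a large constant $N_1$, set
\[
 m=n/N,\qquad K=N^{\delta}\ \text{ with }\delta=10^{-5},\qquad
 \eta=N^{-1/24},
\]
and let $H$ be the largest power of two not exceeding $N^{1/100}$. Note that
$\tau=\eta^8m^{-1/3}$ and $K^3\le m^{1/10}$. The \emph{$m$-slabs} are
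$\cS_i=(im,(i+1)m]$.

A \emph{frame} of order $N$ is a pair $(i,z)$ with $\cS_i\subset(n/4,3n/4]$,
$z\in w_m\ZZ$ and $|z|\le Nw_n$. On each of the nine slabs
$\cS_{i-4},\dots,\cS_{i+4}$ it has the tube with allowance $K^3$ around
transversal coordinate $z$. Cover the endpoint pairs of the two outermost tubes
by $O(K^6)$ boxes. Let the \emph{lists} $P^-$ and $P^+$ be the unions of their
piercing sets in $\cS_{i-4}$ and $\cS_{i+4}$. The frame is \emph{good} if the
following conditions hold, and \emph{bad} otherwise.
\begin{itemize}
\item[(F1)] Both lists have size at most $K^8$.
\item[(F2)] For all $p\in P^-$ and $p'\in P^+$, the conclusion of Lemma
\ref{lem:meet} holds in $\cS_{i-1}$ and in $\cS_{i+1}$, with $X=T^0(p,\cdot)$
and $Y=T^0(\cdot,p')$.
\item[(F3)] If $N=N_*$, then for all $p,p'\in\ZZ^2$ in the rectangle bounding
the tubes, and all levels $l$ between them, any two positions $x$ at level $l$
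with $T^0(p,x)+T^0(x,p')\ge T^0(p,p')-n^{-1/20}$ are at distance less than $2$.
\end{itemize}
Whether a frame is good depends only on the rows of its nine slabs.

\begin{lemma}\label{lem:bad}
A frame of order $N$ is bad with probability at most $N^{-1/30}$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:pierce}, (F1) fails with probability at most
$C_qK^{-q}$. Apply Lemma \ref{lem:meet} conditionally on the rows outside the
slab in question. The probability that (F1) holds and (F2) fails is then at
most $CK^{16}(K^{21}\eta+C_qK^{-q})$.

If (F3) fails, there is an integer $b$ such that the maxima of
$T^0(p,x)+T^0(x,p')$ over $x\ge b+1$ and over $x\le b$ differ by at most
$n^{-1/20}$. Add a drift $\theta$ on $[b,b+1]$ to every row from that of $p$ up
to row $l$. This raises the first maximum by exactly $\theta$ and leaves the
second unchanged. The shift has Cameron--Martin norm $O(|\theta|\sqrt{m_*})$,
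so the difference of the two maxima has density $O(\sqrt{m_*})$. There are
$O(m_*^6)$ choices of $p,p',l,b$. Hence (F3) fails with probability
$O(m_*^7n^{-1/20})$. The sum of the three bounds is at most $N^{-1/30}$ if
$N_1$ is large.
\end{proof}

\subsection{One event for all scales}
Let $\cR_N$ be the event that the following hold.
\begin{itemize}
\item[(R1)] Take any dyadic slab in $(0,n]$ of height $h\ge m$, or any union of
nine consecutive $m$-slabs in $(0,n]$, with $h=9m$. Take endpoints with
transversal coordinates in $[-Nw_n,Nw_n]$ and slope in $[1/2,2]$, and
$t\in[0,\tau]$. Then every geodesic stays within $Kw_h$ of its chord, and
$|T^t-T^0|\le K(h/n)^{1/12}\sigma_h$.
\item[(R2)] For any $H$ consecutive values of $i$ and $H$ consecutive values of
$z$, at most $K$ of these $i$ have a bad frame $(i,z)$ with one of these $z$.
\item[(R3)] If $N=N_*$, then in every row of $(0,n]$ and for all
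$t\in[0,\tau]$, the increments of $W^t_j$ and $W^0_j$ over any subinterval of
$[-n^2,n^2]$ of length at most $m_*^2$ differ by at most $n^{-1/10}$.
\end{itemize}

We have $\PP(\cR_N^c)\le C_qN^{-q}$. For (R1), apply Proposition
\ref{prop:reg} to $N^{O(1)}$ boxes. For (R2), frames whose indices $i$ differ
by at least nine are independent, so Lemma \ref{lem:bad} bounds the failure
probability by $N^{O(1)}(H^2N^{-1/30})^{K/9}$. For (R3), the differences are
Gaussian with standard deviation $O(m_*n^{-1/6})$, and the usual chaining
bound applies.

Let $N_0$ be the least power of two, at least $N_1$, such that $\cR_N$ holds
for all $N_0\le N\le N_*$. If $\cR_{N_*}$ fails, put $N_0=2N_*$. Then
$N_0=O_*(1)$. So Theorem \ref{thm:hit} follows from the pathwise bound
\begin{equation}\label{eq:goal}
 X_n(I,J)\le CN_0^3\,n .
\end{equation}
As $X_n=O(n^2)$, we may assume $N_0\le N_*$. From now on all orders lie in
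$[N_0,N_*]$.

We record two consequences of (R1). First, passing from a dyadic slab of height
$h$ to one of its halves changes the slope of a geodesic by $O(Kh^{-1/3})$.
These changes are geometrically summable. Hence, on a dyadic slab of height
$h\ge m$,
\begin{equation}\label{eq:osc}
 \text{the transversal coordinate of a dynamical geodesic oscillates by }
 O(Kw_h).
\end{equation}
Call a geodesic \emph{tame} at order $N$ if its transversal coordinate is
$O(K^2w_n)$, and oscillates by $O(K^2w_m)$ on each $m$-slab that it crosses.
The same summation shows that a geodesic that is tame at one order is tame, on
those slabs, at all larger orders, with a constant that does not depend on the
order.

Second, let $\pi$ be a tame geodesic at time $t_1$, where $\{t_1,t_2\}=\{0,t\}$
and $t\le\tau$. Let $u,u'$ be points of $\pi$, at most $9m$ rows apart, in
$m$-slabs that it crosses. Then
\begin{equation}\label{eq:stab}
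 T^{t_2}(u,u')\ge\wgt^{t_1}(\pi[u,u'])-\eta\sigma_m/10 .
\end{equation}
To see this, cut $\pi[u,u']$ into $O(1)$ crossings of dyadic slabs of each
height between $m_*$ and $m$, and two end pieces inside $m_*$-slabs. Apply (R1)
to each crossing at its own order, and (R3) to the end pieces. The total loss
is $O(KN^{-1/12}\sigma_m+m_*n^{-1/10})$, which is less than $\eta\sigma_m/10$.

\subsection{Following a time-zero geodesic}
A dynamical geodesic $\gamma$ \emph{visits} the frame $(i,z)$ if its
transversal coordinate at level $im$ lies in $[z,z+w_m)$. For a row
$j\in(n/4,3n/4]$, the frame \emph{of} $(\gamma,j)$ at order $N$ is the visited
frame with $j\in\cS_i$.

\begin{lemma}\label{lem:follow}
Suppose the frames of $(\gamma,j)$ are good at all orders from $N'$ to $N''$.
Then there are $p,p'$ in the lists of the frame of order $N'$ such that the
time-zero geodesic $\Gamma$ from $p$ to $p'$ is tame, and has the following
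property. At every order in $[N',N'']$, the staircases $\gamma$ and $\Gamma$
meet in both slabs adjacent to the slab containing $j$. If $N''=N_*$, then
also $|\gamma(l)-\Gamma(l)|<2$ for $l=j-1,j$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic at time $t$. By \eqref{eq:osc}, it lies in the tubes
of each of its frames.

\smallskip\noindent\textbf{Step 1. The first order.}
Let $(i,z)$ be the frame of order $N'$, and let $b,b'$ be the points of
$\gamma$ at the two ends of its nine slabs. The time-zero geodesic across
$\cS_{i-4}$ between the positions of $\gamma$ contains some $p\in P^-$. Define
$p'\in P^+$ in the same way. Both points have transversal coordinate
$z+O(Kw_m)$. The two time-zero geodesics across the nine slabs with both
transversal endpoints at $z+K^2w_m$, respectively $z-K^2w_m$, are unique. By
(R1) they pass on either side of $p$ and $p'$. They confine $\Gamma$, which is
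therefore tame and lies in the tubes.

Let $\pi$ be the piece of $\gamma$ in $\cS_{i-1}$ or $\cS_{i+1}$, with $\val$
as in (F2). Apply \eqref{eq:stab} to the pieces of $\gamma$ in the two
outermost slabs, and to the two pieces joining them to $\pi$. Then apply (R1)
to $b,b'$. This gives
\begin{align*}
 T^0(b,p)+\val^t(\pi)+T^0(p',b')
 &\ge T^t(b,b')-\tfrac4{10}\eta\sigma_m\ \ge\ T^0(b,b')-\tfrac12\eta\sigma_m\\
 &\ge T^0(b,p)+T^0(p,p')+T^0(p',b')-\tfrac12\eta\sigma_m .
\end{align*}
Since $\Gamma$ lies in the tubes, its piece is the maximiser in (F2), and
$M=T^0(p,p')$. Hence $\pi$ meets $\Gamma$.

\smallskip\noindent\textbf{Step 2. The next order.}
Suppose $u,u'$ are meeting points in the two adjacent slabs at some order, and
let $(i,z)$ be the frame at twice that order. In terms of the new slabs, $u$
lies in $\cS_{i-3}\cup\cS_{i-2}\cup\cS_{i-1}$, and $u'$ lies in
$\cS_{i+1}\cup\cS_{i+2}\cup\cS_{i+3}$. The nine new slabs are contained in the
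five central old ones, so $\Gamma$ crosses all of them. It is tame and meets
$\gamma$, so it lies in the new tubes. It therefore passes through points
$\tilde p,\tilde p'$ of the new lists.

Let $\pi$ be the piece of $\gamma$ in $\cS_{i-1}$ or $\cS_{i+1}$. If this slab
contains $u$ or $u'$, there is nothing to prove. Otherwise it lies between
them. Use \eqref{eq:stab} twice along $\gamma$ and once along $\Gamma$. For the
pair $\tilde p,\tilde p'$ we get
\begin{align*}
 \val^t(\pi)&\ge\wgt^0(\Gamma[\tilde p,u])+T^t(u,u')
 +\wgt^0(\Gamma[u',\tilde p'])-\tfrac2{10}\eta\sigma_m\\
 &\ge T^0(\tilde p,\tilde p')-\tfrac3{10}\eta\sigma_m .
\end{align*}
By (F2), $\pi$ meets $\Gamma$.

\smallskip\noindent\textbf{Step 3. The last order.}
At order $N_*$, take meeting points $u\in\cS_{i-1}$ and $u'\in\cS_{i+1}$.
Choose points $\tilde p,\tilde p'\in\ZZ^2$ of $\Gamma$ in $\cS_{i-2}$ and
$\cS_{i+2}$. By (R3) and the optimality of $\gamma$ at time $t$, replacing
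$\Gamma[u,u']$ with $\gamma[u,u']$ lowers the time-zero weight by
$O(m_*n^{-1/10})<n^{-1/20}$. Now (F3) gives the last assertion.
\end{proof}

\subsection{Counting frames and cells}

\begin{proof}[Proof of Theorem \ref{thm:hit}]
For the purpose of counting, declare all frames of order $N_0$ bad. Let $NV_N$
be the number of frames of order $N$ visited by some dynamical geodesic, and let
$NB_N$ be the number of these that are bad. By \eqref{eq:osc},
$B_N\le V_N\le CN$.

Consider the frame of $(\gamma,j)$ at order $N$. Let $N'\le N$ be the largest
order at which the frame of $(\gamma,j)$ is bad. If $N'<N$, apply Lemma
\ref{lem:follow} from order $2N'$ to order $N$. Write $K'=(N')^\delta$. Given
the bad frame, \eqref{eq:osc} leaves $O(K')$ choices for the frame of order
$2N'$. By (F1) there are then $O(K'^{17})$ choices for $\Gamma$. Given
$\Gamma$, tameness and the meeting property leave $O(K^2)$ frames of order $N$
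in each of at most $N/N'$ slabs. Therefore
\begin{equation}\label{eq:V}
 V_N\le CK^{19}\sum_{N'\le N}B_{N'} .
\end{equation}

Next let $N>N_0^2$, so that $N/H\ge N_0$. By \eqref{eq:osc}, the geodesics that
visit a given frame of order $N/H$ visit, within its central slab, only
$O(KH^{2/3})\le H$ consecutive values of $z$ at order $N$. By (R2), only
$O(K^2H^{2/3})$ of the corresponding frames are bad. With \eqref{eq:V}, this
gives
\[
 B_N\le CK^2H^{-1/3}V_{N/H}\le N^{-1/400}\sum_{N'<N}B_{N'} .
\]
The product of $1+N^{-1/400}$ over powers of two converges, and the orders up
to $N_0^2$ contribute $O(N_0^2)$. So $\sum_NB_N\le CN_0^2$, and then
\begin{equation}\label{eq:B}
 \sum_NN^{1/800}B_N\le CN_0^3 .
\end{equation}

Finally, take a cell visited by $\gamma$ in row $j$. Charge it to the bad frame
of $(\gamma,j)$ of largest order $N'\le N_*$. A frame of order $N_*$ is charged
$O(m_*^2)$ cells, and $m_*\le N_*^{1/800}$. If $N'<N_*$, Lemma
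\ref{lem:follow} places the cell within horizontal distance $2$ of one of
$O(K'^{17})$ tame geodesics, inside the central slab of the frame. Each of
these accounts for $O(n/N')$ cells. In both cases the frame is charged
$O((N')^{1/800}n/N')$ cells. Summing with \eqref{eq:B} proves \eqref{eq:goal}.
\end{proof}

\section{Exceptional times}\label{sec:exc}

\subsection{Directions of bigeodesics}

\begin{lemma}\label{lem:dir}
Almost surely, for all $t$, every non-trivial bigeodesic $\gamma$ of $W^t$
crosses all rows, and $\gamma(j)/j$ stays in a compact subset of $(0,\infty)$
as $j\to\pm\infty$.
\end{lemma}

\begin{proof}
It suffices to treat $t\in[0,1]$ and $j\to+\infty$. Below, $m$ runs through
powers of two. Fix a rational position $x_0$ at a level $i$. For a staircase
from this point, let $\rho_m$ be its slope across $(i,i+m]$, with
$\rho_m=\infty$ if it never leaves that slab.

Apply Proposition \ref{prop:reg}(a), after rescaling, to polynomially many
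boxes and time intervals. By the Borel--Cantelli lemma, for all large $m$ and
all $t\in[0,1]$, every geodesic from $x_0$ with
$\rho_{2m}\in[2^{-m^4},2^{m^4}]$ satisfies
\begin{equation}\label{eq:straight}
 |\rho_m/\rho_{2m}-1|\le m^{-1/4}.
\end{equation}
By exchanging pieces, a geodesic with $\rho_{2m}>2^{m^4}$ lies weakly to the
right of some geodesic with $\rho_{2m}=2^{m^4}$. It therefore has
$\rho_m\ge2^{m^4-1}$.

Start $\gamma$ at a rational point interior to one of its horizontal segments.
Then $\rho_m\ge c(\gamma)/m$. If $\rho_m<2^{m^4-1}$ for one sufficiently large
$m$, then by induction \eqref{eq:straight} applies at all later scales. In this
case $\rho_m$ converges in $(0,\infty)$, and the conclusion follows from
monotonicity of $\gamma$.

Otherwise $\gamma(i+m)\ge2^{m^4}$ for all large $m$. We show that $\gamma$ then
has no vertical step, a contradiction. Suppose it leaves row $j$ at position
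$z$, and put $x_r=2^{rm}$ for $1\le r\le m^3$. For large $m$, it makes at most
$2m$ vertical steps between $z$ and $2^{m^4}$. So it spends at least $m^2/3$
consecutive intervals $[x_{r-1},x_r]$ in a single row $j'\in(j,j+2m]$.

Gaussian tail bounds show that, almost surely for all large $m$, we have
$|W^t_l(y)|\le m\sqrt{x_r}$ whenever $t\in[0,1]$, $j\le l\le j+2m$, $r\le m^3$
and $|y|\le x_r$. For one of the above intervals, compare $\gamma$ with the
staircase that stays in row $j$ from $z$ to $x_r$. Optimality gives
\[
 \zeta^t_r:=\frac{(W^t_j-W^t_{j'})(x_r)-(W^t_j-W^t_{j'})(x_{r-1})}{\sqrt{x_r}}
 \le Cm^22^{-m/2}\le1 .
\]
For fixed $j,j'$, the $\zeta_r$ are independent stationary OU processes with
variances in $[1,2\Lambda]$. Except with probability $e^{-cm^2}$, none of them
oscillates by more than $1$ on any interval of a time mesh of spacing $m^{-3}$.
At a mesh time, $m^2/3$ given ones are all at most $2$ with probability at most
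$e^{-cm^2}$. There are polynomially many choices of $j'$, of the run of $r$,
and of the mesh time. By the Borel--Cantelli lemma, this case does not occur.
\end{proof}

\subsection{Bounded capacities}
We use the potential theory of the OU process on Wiener space
\cite{Fuk84,MR92}, whose Dirichlet form is $\mathcal E(f)=\EE\|Df\|^2$. Let $O$
be an open set of environments with hitting time $\varsigma_O$, and let
$\lambda>0$. The function $e=\EE[e^{-\lambda\varsigma_O}\mid W^0]$ belongs to
$\mathbb D^{1,2}$ and equals one on $O$. It minimises
$\mathcal E(f)+\lambda\EE f^2$ among functions that are at least one almost
everywhere on $O$, and the minimum is $\lambda\EE e$. The next lemma carries
out the use of reversibility suggested in \cite[Section 9]{Bha26a}.

\begin{lemma}\label{lem:cap}
Let $F_1,F_2,\dots$ be closed sets of environments, each depending on finitely
many rows over a compact interval. Suppose that $\tau_l\to0$ and
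\[
 \PP(W^t\in F_l\text{ for some }t\in[0,\tau_l])\le C\tau_l .
\]
Then almost surely $W^t\notin\bigcap_lF_l$ for all $t$.
\end{lemma}

\begin{proof}
By continuity of $t\mapsto W^t$, some open neighbourhood $O_l$ of $F_l$
satisfies the same bound with $2C$. Let $e_l$ be the above function for $O_l$
and $\lambda=1/\tau_l$. Splitting time into intervals of length $\tau_l$ gives
$\EE e_l\le4C\tau_l$. Hence
\[
 \mathcal E(e_l)+\tau_l^{-1}\EE e_l^2\le4C .
\]
So $e_l$ is bounded in $\mathbb D^{1,2}$ and tends to zero in $L^2$. It
therefore tends to zero weakly in $\mathbb D^{1,2}$. By Mazur's lemma, there
are finite convex combinations $f$ of the $e_l$ with $\mathcal E(f)+\EE f^2$
arbitrarily small. Each equals one on a finite intersection $O$ of the $O_l$,
which is open and contains $\bigcap_lF_l$. The minimising property with
$\lambda=1$ gives $\EE e^{-\varsigma_O}\le\mathcal E(f)+\EE f^2$. Thus
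$\bigcap_lF_l$ is not hit at positive times, and by stationarity it is never
hit.
\end{proof}

\subsection{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $L$ and a large power of two $n$. For $n/4<k\le3n/4$, let $D_k(v)$ be the
conditional probability, given $v$, of the following event: at some time in
$[0,n^{-1/3}]$, a geodesic across $(0,n]$ with horizontal displacement in
$[n/L,Ln]$ visits the cell $[0,1]\times\{k\}$. Tile the line by intervals $I_s$
of length $w=\lfloor n^{2/3}\rfloor$. Only $O(n^{1/3})$ values of $s$ are
compatible with a start in $I_0$. By horizontal translation invariance and
Theorem \ref{thm:hit},
\[
 \sum_kD_k(v)\le\frac1w\sum_s\EE[X_n(I_0,I_s)\mid v]\le Cn^{2/3}.
\]
So $\EE D_k\le Cn^{-1/3}$ for some deterministic $k=k_n$.

Let $F_n$ be the set of environments in which some geodesic across
$(-k_n,n-k_n]$, with displacement in $[n/L,Ln]$, visits $[0,1]\times\{0\}$. It
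is closed, by compactness. Stationarity of $v$ gives
\[
 \PP(W^t\in F_n\text{ for some }t\in[0,n^{-1/3}])\le Cn^{-1/3}.
\]
By Fatou's lemma, for almost every $v$ the same bound holds conditionally along
a subsequence, with a constant depending on $v$. Apply Lemma \ref{lem:cap} to
each tail of this subsequence. Almost surely, there is no time at which $W^t$
belongs to $F_n$ for all large $n$.

By Lemma \ref{lem:dir}, a non-trivial bigeodesic at time $t$ visits some cell
of row $0$. If this cell is $[0,1]\times\{0\}$, the same lemma shows that, for
some integer $L$, we have $W^t\in F_n$ for all large $n$. A countable union
over $L$ and over the cells of row $0$ completes the proof.
\end{proof}

\section{Further questions}

Sections \ref{sec:avoid} and \ref{sec:multi} rely mainly on planarity,
independence of rows, positive correlation, log-concavity and Proposition
\ref{prop:reg}. The first four are available for lattice LPP with Gaussian
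weights. The last uses the Brownian rows twice: scaling gives the curvature of
the limit shape, and the pairing in Section \ref{sec:ibp} reduces to one term.

\begin{question}
Does Theorem \ref{thm:main} hold for lattice first or last passage percolation
with i.i.d.\ continuous weights?
\end{question}

This is the original question of \cite{Bha25a}, and our results do not settle
it. One may also ask how close the present model is to having exceptional
times. Suppose that $v_j$ decays slowly as $|j|\to\infty$. Heuristically, scale
$n$ then contributes an amount of order $v_n$ to the energy in a second moment
argument. We have not made this rigorous.

\begin{question}
For even, slowly varying sequences $v$ that decrease in $|j|$, do exceptional
times exist exactly when $\sum_{j\ge1}v_j/j<\infty$?
\end{question}

\end{document}
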